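\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\schub}{\mathfrak{S}}
\newcommand{\ds}[2]{\big\langle {#1}\big\rangle_{#2}}
\newcommand{\SP}{\#\mathsf{P}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\low}{\operatorname{low}}
\newcommand{\eb}{\mathbf{e}}

\begin{document}

\title[Schubert coefficients and generic points]{Divided symmetrization, Schubert coefficients and generic points}
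\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Replacing the path in Postnikov's divided symmetrization by a unit interval graph yields the Schubert coefficients of an arbitrary regular Hessenberg variety. We show that these numbers include all structure constants of the flag variety. We then prove that both families, the second in every classical type, are in $\SP$ provided that the class $\mathsf{E}$ requires exponential space. Under this standard hypothesis, Pak's conjecture that Schubert structure constants have no combinatorial interpretation is therefore false. The proof rests on an unconditional theorem: an explicit Cantor set meets every thin semialgebraic set in few points, all of which can be reconstructed in small space. It follows that the hypothesis is equivalent to the possibility of writing down a single generic point in polynomial time.
\end{abstract}

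\maketitle

\section{Introduction}

Let $h:[n]\to[n]$ be a \emph{Hessenberg function}, that is, a weakly increasing map with $h(i)\geq i$. For a polynomial $f$ of degree $\sum_i(h(i)-i)$, consider the scalar
\[
\ds{f}{h}\coloneqq\sum_{\pi\in S_n}\pi\cdot\left(\frac{f(x_1,\dots,x_n)}{\prod_{i<j\leq h(i)}(x_i-x_j)}\right).
\]
When $h=(2,3,\dots,n,n)$ this is Postnikov's divided symmetrization \cite{Pos09}. Nadeau and Tewari \cite{NT19} took it up because its values $a^h_w\coloneqq\ds{\schub_w}{h}$ on Schubert polynomials are the coefficients of the class of the Peterson variety. They interpreted these numbers by tableaux for Grassmannian $w$, and later found a positive formula \cite{NT20} and a combinatorial interpretation \cite{NT24} for all $w$.

For general $h$, the $a^h_w$ are the Schubert coefficients of a regular Hessenberg variety. The known formulas \cite{AT10,KSS26} express them as sums of the structure constants $c_{uv}^w$ of the flag variety. We will see that, conversely, every $c_{uv}^w$ is one of these coefficients. Extending the interpretation of Nadeau and Tewari to all $h$ is thus the same as finding a combinatorial interpretation for the $c_{uv}^w$, which is Problem~11 in Stanley's list \cite{Sta00}.\smallskip

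Following Pak \cite{Pak24}, we take this to mean membership in the class $\SP$: the numbers should count objects of polynomial size that can be recognized in polynomial time. Rules of this kind exist for special families, see for instance \cite{KZ17,Yu26}, and Pak conjectured that there is none in general \cite[Conjecture~10.1]{Pak24}. For the weaker question of whether $c_{uv}^w>0$, Pak and Robichaux obtained a positive rule from the generalized Riemann hypothesis and a circuit lower bound assumption \cite{PR25a}, and then an unconditional randomized algorithm \cite{PR25b}. The recent preprint \cite{SS26} treats $\SP$-hardness and conditional $\SP$-completeness. We use nothing from it, and we claim no priority for conditional membership as such.

Our hypothesis concerns only deterministic time and space, and involves neither circuits nor advice.
\begin{quote}
\textbf{(TS)} There are a language $\mathcal{L}$ decidable in time $2^{O(r)}$ on inputs of length $r$, and an $\varepsilon>0$, such that any algorithm running in space $2^{\varepsilon r}$ decides $\mathcal{L}$ correctly on only finitely many lengths $r$.
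\end{quote}
In words, $\mathsf{E}$ requires exponential space. Assumptions of this type have been used in derandomization since Sipser \cite{Sip88}, see also Lu \cite{Lu01}. Here is our first main result.

\begin{theorem}\label{thm:main1}
Assume \textup{(TS)}. Then the structure constants $c_{uv}^w$ of the flag varieties of types $A$, $B$, $C$ and $D$ are in $\SP$, and so are the numbers $a^h_w$.
\end{theorem}

The rule counts the cells of a fine grid that contain a solution of a Schubert problem. This works as soon as the three flags are quantitatively generic, and random flags are. The difficulty is to name \emph{one} generic triple. The classical choice by repeated squaring \cite{BC06} has exponentially many digits. A pseudorandom generator \cite{NW94} gives a list of triples, most of them generic, but there is no known way to take a majority vote inside $\SP$.

We resolve this with a Cantor set. For $N\geq2$, put $e_i=18N^2+i$ for $i\in[N]$, and $e=19N^2$. To a binary string $t=t_1\cdots t_m$ we attach the point
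\begin{equation}\label{eq:Gamma}
\Gamma(t)\coloneqq\Big(\sum_{j=1}^m t_j2^{-e_1j},\dots,\sum_{j=1}^m t_j2^{-e_Nj}\Big)\in[0,1]^N .
\end{equation}
A formula over the reals has \emph{size} $\sigma$ if it has at most $\sigma$ variables and length at most $2^\sigma$; see Section~\ref{subsec:formulas}. Our second main result is unconditional.

\begin{theorem}\label{thm:main2}
There are an algorithm $\mathcal{D}$ and a constant $C$ with the following property. Let $B\subseteq\bR^N$ be defined by a formula $\Psi$ of size $\sigma$, let $m\leq2^\sigma$, and suppose that $B$ contains no cube of side $2^{-e(m+2)}$. For each $t\in\{0,1\}^m$ with $\Gamma(t)\in B$, there is a string $\alpha$ of length at most $\sigma^C$ such that $\mathcal{D}(\Psi,\alpha)$ prints $t$ in space $\sigma^C$.
\end{theorem}

In particular fewer than $2^{\sigma^C+1}$ of the $2^m$ points $\Gamma(t)$ lie in $B$, although $m$ may be exponential in $\sigma$. So any string that is mildly hard to print gives a generic point. This leads to a characterization of our hypothesis, made precise in Section~\ref{subsec:generic}.

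\begin{theorem}\label{thm:main3}
Hypothesis \textup{(TS)} holds if and only if every thin family of semialgebraic sets can be avoided in deterministic polynomial time.
\end{theorem}

We do not prove membership in $\SP$ unconditionally, and the objects we count are not tableaux or puzzles. By Theorem~\ref{thm:main3}, a choice of flags that does without (TS) would have to use more about Schubert problems than their definability.

Several ingredients have well-known ancestors. Certifying a root by Newton's method goes back to Smale \cite{Sma86}; it was used on grids in \cite{CKMW08} and for Schubert problems in \cite{HHS12}. Lemma~\ref{lem:volume} is an elementary case of Yomdin's quantitative Sard theorem \cite{Yom83}. The map $\Gamma$ evaluates one polynomial along a geometric progression, as folded Reed--Solomon codes do \cite{GR08}. Theorem~\ref{thm:main2} may be seen as a metric and decodable counterpart of the variety evasive sets of Dvir, Koll\'ar and Lovett \cite{DKL14}.
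\medskip

\textbf{Outline of the article:} Section~\ref{sec:background} fixes conventions and states the results that we quote. Section~\ref{sec:hess} relates the $a^h_w$ to structure constants. Section~\ref{sec:rule} gives a counting rule that depends on a generic point. Theorem~\ref{thm:main2} is proved in Section~\ref{sec:cantor}, with one lemma deferred to the appendix. Theorems~\ref{thm:main3} and~\ref{thm:main1} are deduced in Section~\ref{sec:conclusion}.

\section{Background}\label{sec:background}

We write $[n]=\{1,\dots,n\}$, and $\bD$ for the open unit disc in $\bC$. Logarithms of numbers are in base $2$ unless indicated otherwise. The \emph{$\ell^1$-norm} of a polynomial is the sum of the absolute values of its coefficients. It is submultiplicative.

\subsection{Flag varieties}\label{subsec:flags}
Let $G$ be one of $SL_n(\bC)$, $Sp_n(\bC)$, $SO_n(\bC)$. In the last two cases we use an antidiagonal form with entries $\pm1$, except that the central entry is $2$ when $n$ is odd. The upper triangular matrices in $G$ form a Borel subgroup $\mathsf{B}$. Let $\mathfrak{u}^-$ be the Lie algebra of the group of lower unitriangular matrices in $G$. Let $W$ be the Weyl group, $w_o$ its longest element, and $L=\ell(w_o)$.

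With these choices, the homomorphism $\varphi_i:SL_2\to G$ attached to a simple root is given by integer polynomials of degree at most $2$. Moreover, $\mathfrak{u}^-$ has a basis of $L$ root vectors with disjoint supports and entries in $\{0,\pm1,\pm2\}$, each having an entry equal to $1$. Coordinates in this basis are thus certain matrix entries.

Let $X_w=\overline{\mathsf{B}w\mathsf{B}/\mathsf{B}}$ and $\sigma_w=[X_{w_ow}]$. The structure constants are defined by $\sigma_u\sigma_v=\sum_wc_{uv}^w\sigma_w$. They vanish unless $\ell(u)+\ell(v)=\ell(w)$, in which case Kleiman's theorem \cite{Kle74} gives
\begin{equation}\label{eq:kleiman}
c_{uv}^w=|g_1X_{w_ou}\cap g_2X_{w_ov}\cap g_3X_w|\quad\text{for general }g_1,g_2,g_3\in G.
\end{equation}
In type $A$, the class $\sigma_w$ is represented by $\schub_w$, where $x_i$ is the first Chern class of $(V_i/V_{i-1})^*$ on the variety $Fl(n)$ of flags $V_\bullet$.

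\subsection{Counting and space}\label{subsec:complexity}
We refer to \cite{AB09} for complexity theory. A function $c$ from strings to nonnegative integers is in $\SP$ if there are a polynomial $p$ and a polynomial time test such that $c(I)$ is the number of strings $z$ of length at most $p(|I|)$ for which $(I,z)$ passes the test. Weyl group elements are given as (signed) permutations in one-line notation.

Space means work space: the input is read-only and the output is write-only. We use two standard facts. First, iterated sums and products, quotients and roundings of rational numbers of total length $2^\sigma$ can be computed in space $\sigma^{O(1)}$. Second, a chain of $p$ algorithms running in space $\sigma$, each reading an input of length at most $2^\sigma$ together with the output of its predecessor, can be executed in space $O(p\sigma)$ by recomputing intermediate outputs on demand.

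\subsection{Semialgebraic sets}\label{subsec:formulas}
A \emph{formula} consists of at most three blocks of quantifiers over $\bR$, followed by a Boolean expression in sign conditions on integer polynomials. Polynomials are written densely, so those in a formula of size $\sigma$ have degree at most $2^\sigma$.

\begin{theorem}[\cite{Ren92,Nef94}]\label{thm:QE}
The following can be done in space $\sigma^{O(1)}$.
\begin{enumerate}
\item Given a formula of size $\sigma$, print an equivalent quantifier-free formula of size $\sigma^{O(1)}$.
\item Given a nonzero univariate integer polynomial written with at most $2^\sigma$ bits, list its roots with error at most $2^{-2^\sigma}$.
\end{enumerate}
\end{theorem}

Part (1) is due to Renegar \cite[Theorem~1.2]{Ren92} and part (2) to Neff. Both are stated there in terms of parallel time, which can be simulated by space with polynomial overhead \cite{FW78}.

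\section{Divided symmetrization and Hessenberg varieties}\label{sec:hess}

For a diagonal matrix $X$ with distinct entries, the variety $\Hess(h)$ of flags with $XV_i\subseteq V_{h(i)}$ for all $i$ is smooth. By Anderson and Tymoczko \cite{AT10}, its class is
\begin{equation}\label{eq:AT}
[\Hess(h)]=\prod_{j>h(i)}(x_i-x_j)=\sum_{\substack{v^{-1}u=w_h\\ \ell(u)+\ell(v)=\ell(w_h)}}\sigma_u\,\sigma_{w_ovw_o},
\end{equation}
where $w_h$ has code $(n-h(1),\dots,n-h(n))$. Integration over $Fl(n)$ is antisymmetrization followed by division by the Vandermonde determinant. Hence $\ds{f}{h}=\int_{\Hess(h)}f$.

\begin{proposition}\label{prop:universal}
Let $u,v,w\in S_n$ with $\ell(u)+\ell(v)=\ell(w)$, and put $w'=w_ow$. Define $h$ on $[3n]$ by $h(i)=\min(i+n,3n)$, and $\pi\in S_{3n}$ by
\[
\pi(i)=2n+u(i),\qquad \pi(n+i)=v(i),\qquad \pi(2n+i)=n+w'(i)\qquad(i\in[n]).
\]
Then $a^h_\pi=c_{uv}^w$. Consequently, the numbers $a^h_w$ are in $\SP$ if and only if the type $A$ structure constants are.
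\end{proposition}

\begin{proof}
Split the variables into three consecutive blocks $\mathbf{x},\mathbf{x}',\mathbf{x}''$ of size $n$. The standard factorizations of Schubert polynomials give
\[
\schub_\pi=(x_1\cdots x_n)^{2n}\,\schub_u(\mathbf{x})\,\schub_v(\mathbf{x}')\,\schub_{1^n\times w'}(\mathbf{x}',\mathbf{x}'').
\]
The first factor is the pullback of the class of a point under $V_\bullet\mapsto V_n$. So $a^h_\pi$ is the integral of the other three factors over a general fiber of this map on $\Hess(h)$, and that fiber is reduced by generic smoothness.

A general $n$-plane $U$ satisfies $\bC^{3n}=U\oplus XU\oplus X^2U$, since this holds for the span of $\xi,X^3\xi,\dots,X^{3n-3}\xi$ with $\xi$ a cyclic vector. If $V_n=U$, the Hessenberg conditions say exactly that $V_{n+i}=U\oplus XV_i$ and $V_{2n+i}=U\oplus XU\oplus X^2V_i$ for $i\in[n]$. The fiber is therefore $Fl(n)$, and both $\mathbf{x}'$ and $\mathbf{x}''$ restrict to $\mathbf{x}$. The last factor above is symmetric in $\mathbf{x}'$ and equals $\schub_{w'}(\mathbf{x}'')$ at $\mathbf{x}'=0$, so it restricts to $\sigma_{w'}$. We get $a^h_\pi=\int\sigma_u\sigma_v\sigma_{w'}=c_{uv}^w$.

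This proves one implication of the last claim. The other follows from \eqref{eq:AT}, because $\SP$ is closed under sums over index sets recognizable in polynomial time.
\end{proof}

\section{A counting rule with a generic point}\label{sec:rule}

\subsection{Enumerative functions}
Throughout this section we identify $\bC^M$ with $\bR^N$, where $N=2M$.

\begin{definition}\label{def:enumerative}
A function $c$ is \emph{enumerative} if to each input $I$ are attached integers $M\geq1$, $q\geq0$ and $s\geq\max(2,M,q)$, computable in unary in polynomial time, and polynomial maps $F_\chi:\bC^M\to\bC^M$ for $\chi\in\{0,1\}^q$, such that:
\begin{enumerate}
\item the components of $F_\chi$ have integer coefficients, degree at most $s$ and $\ell^1$-norm at most $2^s$;
\item $F_\chi(x)$ is computable in polynomial time from $I$, $\chi$ and $x\in\bQ^N$;
\item for almost every $y\in[0,1]^N$, there are exactly $c(I)$ pairs $(\chi,x)$ with $x\in\bD^M$ and $F_\chi(x)=y$.
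\end{enumerate}
\end{definition}

The Jacobian matrix $F_\chi'(x)$ is then computable in polynomial time as well, by interpolation along coordinate lines.

\begin{proposition}\label{prop:enumerative}
The function $(G,u,v,w)\mapsto c_{uv}^w$ is enumerative.
\end{proposition}

\begin{proof}
If $\ell(u)+\ell(v)\neq\ell(w)$, use a constant map. Otherwise put $(w_1,w_2,w_3)=(w_ou,w_ov,w)$. Let $Z$ be the variety whose points consist of a gallery from $\mathsf{B}$ to some $p\mathsf{B}$, and three galleries from $p\mathsf{B}$ to some $g_1\mathsf{B},g_2\mathsf{B},g_3\mathsf{B}$. The types of these galleries are fixed reduced words for $w_o,w_1^{-1},w_2^{-1},w_3^{-1}$. Then $Z$ is a tower of $\mathbb{P}^1$-bundles of dimension $L+\sum_j\ell(w_j)=3L$.

Bott--Samelson maps are birational, so $Z$ maps birationally onto the variety of quadruples with $p\mathsf{B}\in\bigcap_jg_jX_{w_j}$. By \eqref{eq:kleiman}, a general fiber of $Z\to(G/\mathsf{B})^3$ has $c_{uv}^w$ points.

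Cover each $\mathbb{P}^1$ by two closed unit discs, using the matrices
\[
\gamma_i^0(x)=\varphi_i\begin{pmatrix}x&-1\\1&0\end{pmatrix},\qquad
\gamma_i^1(x)=\varphi_i\begin{pmatrix}1&0\\x&1\end{pmatrix}.
\]
Multiplying these along the galleries gives a chart $\bC^{3L}\to Z$ for each $\chi\in\{0,1\}^{3L}$, together with polynomial matrices $g_j(x)\in G$. The charts map $\bD^{3L}$ injectively onto disjoint sets, which cover $Z$ up to a null set. Thus, for almost every $Y=(Y_1,Y_2,Y_3)\in(\mathfrak{u}^-)^3$, there are exactly $c_{uv}^w$ pairs $(\chi,x)$ with $x\in\bD^{3L}$ and
\begin{equation}\label{eq:flags}
g_j(x)\in\exp(Y_j)\mathsf{B}\qquad(j=1,2,3).
\end{equation}

It remains to clear denominators. Let $\Delta(g)$ be the product of the leading principal minors of $g\in G$. If $\Delta(g)\neq0$, then $g=\low(g)\,b$ with $\low(g)\in\exp(\mathfrak{u}^-)$ and $b\in\mathsf{B}$, and the entries of $\Delta(g)\low(g)$ are products of minors. Since $\low(g)-1$ is nilpotent, $n!\,\Delta(g)^n\log\low(g)$ is an integer polynomial in $g$. Put
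\[
f_0(x)=n!\prod_j\Delta(g_j(x))^n,\qquad f(x)=f_0(x)\,\big(\log\low(g_j(x))\big)_{j}\in\bC^{3L}.
\]
Condition \eqref{eq:flags} says that $f_0(x)\neq0$ and $f(x)=f_0(x)Y$.

Suppose that it holds with $x\in\bD^{3L}$, and that the coordinates of $Y$ have modulus at most $2$. Then the triangular matrices $g_j(x)^{-1}\exp(Y_j)$ have entries at most $2^{n^{O(1)}}$. Now $1/\Delta(g_j(x))$ is a product of at most $n^2$ of these entries. So $K|f_0(x)|>3$ for an explicit integer $K=2^{n^{O(1)}}$. Define
\[
F_\chi(x_0,x)=\big(Kx_0f_0(x)-1,\;Kx_0f(x)\big),\qquad M=3L+1 .
\]
For $(y_0,y)\in[0,1]^N$, the solutions of $F_\chi(x_0,x)=(y_0,y)$ with $x\in\bD^{3L}$ correspond to those of \eqref{eq:flags} with $Y=y/(1+y_0)$. They all have $|x_0|<1$ by the choice of $K$. This proves (3), and (1) and (2) are clear from the construction.
\end{proof}

\subsection{Regular values}
Fix an enumerative function and an input $I$. For $k\geq1$, call $y$ \emph{$k$-regular} if every solution of $F_\chi(x)=y$ with $\max_i|x_i|\leq2$ satisfies
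\begin{equation}\label{eq:regular}
|\det F_\chi'(x)|\geq2^{-k}\qquad\text{and}\qquad\big||x_i|-1\big|\geq2^{-k}\ \text{ for all }i .
\end{equation}
Let $B_k(I)\subseteq\bR^N$ be the set of points that are not $k$-regular.

\begin{lemma}\label{lem:volume}
The set $B_k(I)$ has volume at most $2^{s^{C_0}-k}$, where $C_0$ is an absolute constant. It is defined by a formula of size $(s+\log k)^{O(1)}$ that can be printed in space $(|I|+\log k)^{O(1)}$.
\end{lemma}

\begin{proof}
We have $B_k(I)=\bigcup_\chi F_\chi(A_\chi)$, where $A_\chi$ is the part of the closed polydisc of radius $2$ on which \eqref{eq:regular} fails. The volume of $F_\chi(A_\chi)$ is at most $\int_{A_\chi}|\det F_\chi'|^2$. Where the first condition fails, the integrand is below $4^{-k}$. The second fails on a set of volume $2^{s^{O(1)}-k}$, and the integrand is at most $2^{s^{O(1)}}$ everywhere. This gives the bound.

The definition of $B_k(I)$ is an existential formula in $2N$ real variables. Its polynomials have degree $s^{O(1)}$, and their coefficients can be obtained in the stated space by interpolation on an integer grid.
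\end{proof}

\subsection{The rule}

\begin{proposition}\label{prop:rule}
There is a function in $\SP$ of the input $I$, an integer $k$ in unary and a rational point $y\in[0,1]^N$, which equals $c(I)$ whenever $y$ is $k$-regular.
\end{proposition}

\begin{proof}
Let $y$ be $k$-regular. Its preimages in the closed unit polydisc are nondegenerate and interior, so their number is constant near $y$. By Definition~\ref{def:enumerative}(3) this number is $c(I)$. It therefore suffices to select one object for each solution in $\bD^M$ of $F(x)=y$, where $F=F_\chi$.

We use Euclidean norms on vectors and matrices. Choose $H=2^{k+s^{O(1)}}$ so that, on the polydisc of radius $2$, the map $F'$ is $H$-Lipschitz and $\|F'(x)^{-1}\|\leq H$ at every solution. Set
\[
\epsilon=\frac1{20H^2N^2(N+1)},\qquad \nu=\frac{\epsilon}{10(N+1)},\qquad\rho=N\epsilon .
\]
For $0\leq g\leq N$, the \emph{cells of grid $g$} are the open cubes of side $\epsilon$ with vertices in $\epsilon\big(\bZ+\frac g{N+1}\big)^N$. For a cell $Q$ with center $z$ and $F'(z)$ invertible, put
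\[
T(x)=x-F'(z)^{-1}(F(x)-y),\qquad \xi(Q)=T(z).
\]
Say that $Q$ \emph{passes} if $\|F'(z)^{-1}\|\leq2H$ and $\xi(Q)$ lies in $Q\cap\bD^M$ at distance at least $3\nu$ from $\partial Q$. \emph{We count the triples $(\chi,g,Q)$ such that $Q$ is a passing cell of grid $g$, and $\xi(Q)$ lies in no passing cell of a grid $g'<g$.} This can be tested in polynomial time.

Let $Q$ meet $\bD^M$, with $\|F'(z)^{-1}\|\leq2H$. On the ball of radius $\rho$ about $z$, the map $T$ has Lipschitz constant $2H^2\rho\leq\frac12$, and we have $2H^2\rho^2=\nu$. If $Q$ passes, then $\|T(z)-z\|\leq\rho/2$, so $T$ is a contraction of this ball into itself. The ball then contains a unique solution $x(Q)$, and $\|x(Q)-\xi(Q)\|\leq\nu$. It follows that $x(Q)$ lies in $Q$ at distance at least $2\nu$ from $\partial Q$. It lies in $\bD^M$ by \eqref{eq:regular}.

Conversely, let $x\in\bD^M$ be a solution. In each coordinate the walls of the various grids are $10\nu$ apart, so $x$ comes within $4\nu$ of at most one of them. As there are $N+1$ grids, some cell $Q$ contains $x$ at distance at least $4\nu$ from $\partial Q$. Its center has $\|F'(z)^{-1}\|\leq2H$, and $\|\xi(Q)-x\|=\|T(z)-T(x)\|\leq\nu$. So $Q$ passes and $x(Q)=x$.

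Finally, let $Q$ and $Q'$ pass. If $x(Q)=x(Q')$, then $\xi(Q)\in Q'$ by the estimates above. If $\xi(Q)\in Q'$, then $x(Q)$ lies in the ball attached to $Q'$, so $x(Q)=x(Q')$. Thus, among the passing cells attached to a solution, we count exactly the one with the smallest $g$.
\end{proof}

\section{The Cantor set and thin semialgebraic sets}\label{sec:cantor}

In this section we prove Theorem~\ref{thm:main2}. A point $\Gamma(t)\in B$ is very close to a hypersurface. As we zoom in on it, the apparent multiplicity of the hypersurface can only decrease, so it changes appreciably at few scales. Far from these scales, the points of nearly full multiplicity are close to a hyperplane, and that hyperplane reveals a long run of digits of $t$.

Write $\eb=(e_1,\dots,e_N)$ and $\Lambda=\operatorname{diag}(2^{-e_1},\dots,2^{-e_N})$. Cutting $t$ after $j$ letters gives
\begin{equation}\label{eq:selfaffine}
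\Gamma(t)=\Gamma(t_{\leq j})+\Lambda^j\,\Gamma(t_{>j}).
\end{equation}
We fix $\sigma\geq N$. We say that a string is \emph{recoverable} from some data if a fixed algorithm prints it in space $\sigma^{O(1)}$, given these data and a suitable \emph{hint} of length $\sigma^{O(1)}$. All implied constants are absolute. By Section~\ref{subsec:complexity}, a chain of $\sigma^{O(1)}$ recoveries is again a recovery.

\subsection{Hyperplanes}
We begin with a way to cross an interval quickly, slowing down near a few points.

\begin{lemma}\label{lem:walk}
Let $K\subset\bR$ be finite and $m\geq1$. There are integers $0=j_0<\dots<j_p=m$ with $p=O\big(e(|K|+1)\log2m\big)$ such that each step, say from $j$ to $j+r$, has $r=1$ or $\dist(j,K)>12er$.
\end{lemma}

\begin{proof}
Consider the dyadic intervals $[j,j+r]\subseteq[0,m]$ with $r\geq1$ that satisfy the condition. The maximal ones tile $[0,m]$. The parent of a maximal one of length $r$ either contains $m$ in its interior, or has its left endpoint within $24er$ of $K$. For each $r$ there are $O(e(|K|+1))$ such parents.
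\end{proof}

\begin{lemma}\label{lem:hyperplane}
Let $a\in\bQ^N$ and $b\in\bQ$ be written with $2^{\sigma^{O(1)}}$ bits, with $\|a\|_\infty\geq\frac12$. Let $1\leq q\leq2^\sigma$, and let $\tau$ be a binary string of length at least $q$ such that
\[
|a\cdot\Gamma(\tau)-b|\leq2^{-e(q+1)} .
\]
Then $\tau_{\leq q}$ is recoverable from $(a,b)$.
\end{lemma}

\begin{proof}
Put $\theta_i(j)=|a_i|2^{-e_ij}$. Let $K$ be the set of real $j$ at which two nonzero $\theta_i$ agree, so that $|K|\leq N^2$. Apply Lemma~\ref{lem:walk} to $K$ and $q$. It suffices to recover $\tau_{\leq j+r}$ from $(a,b)$ and $\tau_{\leq j}$ at each step. If $r=1$, the new digit is the hint.

Otherwise, the hint is the index $i$ for which $\theta_i(j)$ is largest. We have $\theta_i(j)\geq2^{-ej-1}$. Since the $e_i$ are distinct integers and $\dist(j,K)>12er$, we also have $\theta_i(j)\geq2^{12er}\theta_{i'}(j)$ for $i'\neq i$. By \eqref{eq:selfaffine}, the number
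\[
\zeta=\frac{b-a\cdot\Gamma(\tau_{\leq j})}{a_i2^{-e_ij}}
\]
differs from the $i$th coordinate of $\Gamma(\tau_{>j})$ by at most
\[
N2^{-12er}+2^{1-e(q+1-j)}\leq(N+2)2^{-e(r+1)}<\tfrac14\,2^{-e_ir}.
\]
The digits after $\tau_{j+r}$ contribute less than $\frac142^{-e_ir}$ to that coordinate. Hence the integer nearest to $2^{e_ir}\zeta$ has the digits $\tau_{j+1},\dots,\tau_{j+r}$ in base $2^{e_i}$.
\end{proof}

\subsection{Apexes}
For a nonzero $P\in\bR[z_1,\dots,z_N]$, let $P_\gamma(z)$ be its Taylor coefficients at $z$, indexed by $\gamma\in\bZ_{\geq0}^N$. Put $\|P\|_z=\max_\gamma|P_\gamma(z)|$ and $\delta=\frac1{3N}$.

\begin{definition}
Let $d$ be a positive integer and $0<\eta<1$. A point $z\in[-1,1]^N$ is a \emph{$(d,\eta)$-apex} of $P$ if
\[
|P_\gamma(z)|\leq\eta^{\max(d,|\gamma|)}\|P\|_z\qquad\text{whenever}\quad\big||\gamma|-d\big|\geq\delta d .
\]
\end{definition}

At an apex, $P$ is dominated by its terms of degree close to $d$. It matters that the bound in the next lemma depends neither on $d$ nor on $\deg P$.

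\begin{lemma}\label{lem:flat}
If $\eta\leq(13N^3)^{-4}$, there are $a\in\bR^N$ and $b\in\bR$ with $\|a\|_\infty=1$ such that $|a\cdot z-b|\leq\eta^{1/4}$ for every $(d,\eta)$-apex $z$ of $P$.
\end{lemma}

The proof is given in Appendix~\ref{app:flat}. We now show that a zero of a polynomial is an apex at most scales.

\begin{lemma}\label{lem:scales}
Let $R\neq0$ have degree at most $D$, and let $R(y^*)=0$. There is a set $K\subset\bR$ with $|K|=O(N\log2D)$ with the following property. If $\dist(j,K)>J>0$, then for some $d\in[D]$ the origin is a $(d,2^{-J})$-apex of $P(z)=R(y^*+\Lambda^jz)$.
\end{lemma}

\begin{proof}
The coefficients of $P$ are $P_\gamma=R_\gamma(y^*)2^{-j\,\gamma\cdot\eb}$. For each real $j$, choose $\gamma(j)$ maximizing $|P_\gamma|$, and put $\mu(j)=\gamma(j)\cdot\eb$. The function $\mu$ is nonincreasing. As $R(y^*)=0$, it takes values in $[E,2ED]$, where $E=18N^2$.

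Let $\delta'=\delta/6=N/E$, so that $E|\gamma|\leq\gamma\cdot\eb\leq(1+\delta')E|\gamma|$. Let $K$ be the set of jumps of $\lfloor\log_{1+\delta'}\mu\rfloor$, which has $O(N\log2D)$ elements. Suppose that $\dist(j,K)>J$, and put $d=|\gamma(j)|$. Then
\[
\mu(j-J)\leq(1+\delta')^2Ed\leq(1+\tfrac\delta2)Ed,\qquad \mu(j+J)\geq(1-\delta')Ed .
\]
Comparing $\gamma$ with the maximizers at $j-J$ and at $j+J$ gives
\[
|P_\gamma|\leq2^{-J(\gamma\cdot\eb-\mu(j-J))}\|P\|_0,\qquad
|P_\gamma|\leq2^{-J(\mu(j+J)-\gamma\cdot\eb)}\|P\|_0 .
\]
If $|\gamma|\geq(1+\delta)d$, then $\gamma\cdot\eb-\mu(j-J)\geq E\delta|\gamma|/4\geq|\gamma|$. If $|\gamma|\leq(1-\delta)d$, then $\mu(j+J)-\gamma\cdot\eb\geq E(\delta-2\delta')d\geq d$. The claim follows.
\end{proof}

\subsection{Reconstruction}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
We must show that $t$ is recoverable from $\Psi$. Compute a quantifier-free formula for $B$ by Theorem~\ref{thm:QE}(1). The cube of side $2^{-e(m+2)}$ centered at $\Gamma(t)$ meets both $B$ and its complement. So some nonzero polynomial $R$ in this formula vanishes at a point $y^*$ of the cube. We include the position of $R$ in the hint. Its degree is at most $D=2^{\sigma^{O(1)}}$, so the set $K$ of Lemma~\ref{lem:scales} has $\sigma^{O(1)}$ elements.

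Apply Lemma~\ref{lem:walk} to $K$ and $m$, and include the resulting sequence in the hint. It suffices to recover $t_{\leq j+r}$ from $\Psi$ and $t_{\leq j}$ at each step. If $r=1$, the new digit is the hint.

Suppose then that $\dist(j,K)>12er$. Put $\eta=2^{-12er}$, which is at most $(13N^3)^{-4}$, and
\[
P(z)=R\big(\Gamma(t_{\leq j})+\Lambda^jz\big),\qquad z^*=\Lambda^{-j}\big(y^*-\Gamma(t_{\leq j})\big).
\]
By \eqref{eq:selfaffine} and $j+r\leq m$, we have
\begin{equation}\label{eq:close}
\|z^*-\Gamma(t_{>j})\|_\infty\leq2^{-e(r+2)} .
\end{equation}
In particular $z^*\in[-1,1]^N$. By Lemma~\ref{lem:scales}, $z^*$ is a $(d,\eta)$-apex of $P$ for some $d\leq D$, which we add to the hint.

The set $S$ of all $(d,\eta)$-apexes of $P$ is defined by a quantifier-free formula of size $\sigma^{O(1)}$, and we can print that formula in space $\sigma^{O(1)}$. Let $\mathcal{A}$ be the set of pairs $(a,b)$ with $\|a\|_\infty=1$ and $|a\cdot z-b|\leq2^{-3er}$ for all $z\in S$. It is nonempty by Lemma~\ref{lem:flat}, and compact because $S\neq\emptyset$. Let $(a,b)$ be its lexicographically least element.

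Each coordinate of $(a,b)$ is the only real number satisfying an explicit formula of size $\sigma^{O(1)}$ with quantifiers $\exists\forall\exists$. After quantifier elimination, it must be a root of one of the nonzero polynomials obtained. We let the hint say which polynomial and which root. By Theorem~\ref{thm:QE}(2), we recover a rational pair $(\tilde a,\tilde b)$ within $2^{-e(r+2)}$ of $(a,b)$ in each coordinate. Since $z^*\in S$, inequality \eqref{eq:close} gives
\[
|\tilde a\cdot\Gamma(t_{>j})-\tilde b|\leq2^{-3er}+(2N+1)2^{-e(r+2)}\leq2^{-e(r+1)} .
\]
Lemma~\ref{lem:hyperplane}, with $\tau=t_{>j}$ and $q=r$, now recovers $t_{j+1},\dots,t_{j+r}$.
\end{proof}

\section{Removing the generic point}\label{sec:conclusion}

\subsection{Generic points in polynomial time}\label{subsec:generic}
A \emph{thin family} assigns to each string $I$ an integer $N\geq2$, computable in unary in polynomial time, and sets $B_{I,m}\subseteq\bR^N$ for $m\geq1$, subject to two conditions. First, $B_{I,m}$ contains no cube of side $2^{-e(m+2)}$. Second, it is defined by a formula of size $(|I|+\log m)^{O(1)}$ that can be printed from $(I,m)$ in space $(|I|+\log m)^{O(1)}$. An algorithm \emph{avoids} the family if, for all but finitely many $I$, it outputs a nonempty string $t$ with $\Gamma(t)\notin B_{I,|t|}$.

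\begin{proof}[Proof of Theorem~\ref{thm:main3}]
Assume (TS), and fix a one-tape machine deciding $\mathcal{L}$ in time $2^{O(r)}$. Let $T_r$ be the binary string that lists its computation tables on all inputs of length $r$. It can be computed in time $2^{O(r)}$. As tables obey local rules, space $O(r)$ suffices to check whether a given string equals $T_r$, and then to read off $\mathcal{L}$ at length $r$.

Fix a thin family and a large constant $A$. On input $I$, output $T_r$ with $r=\lceil A\log|I|\rceil$. This takes polynomial time. Suppose that $\Gamma(T_r)\in B_{I,|T_r|}$ for infinitely many $I$. Once $I$ is long enough we have $\log|T_r|\leq|I|$. By Theorem~\ref{thm:main2}, the string $T_r$ can then be printed in space $|I|^{C_1}$ from $I$ and a hint of length $|I|^{C_1}$, where $C_1\geq1$ does not depend on $A$. Note that $|I|^{C_1}\leq2^{C_1r/A}$.

Now consider the following algorithm on inputs of length $r$. It runs through all pairs of a string $I$ and a hint, both of length at most $2^{C_1r/A}$. For each pair it runs the reconstruction within space $2^{C_1r/A}$ and tests whether the output is $T_r$. If so it reads off the answer, and if no pair succeeds it rejects. This algorithm uses space $O(2^{C_1r/A})$ and decides $\mathcal{L}$ on infinitely many lengths. For $A>C_1/\varepsilon$ this contradicts (TS).

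For the converse take $N=2$. Let $B_{I,m}$ be the set of points $\Gamma(t)$ such that $t\in\{0,1\}^m$ is printed, on a fixed universal machine, by a program of length at most $|I|$ within space $|I|$. These sets have fewer than $2^{|I|+1}$ points, and they form a thin family. Suppose that an algorithm avoids it in time $|I|^A$.

For each $r$, let $t^{(r)}$ be its output on $1^n$, where $n=\lfloor2^{r/A}\rfloor$. Let $\mathcal{L}$ be the language whose truth table at length $r$ is $t^{(r)}$ padded with zeros. It is decidable in time $2^{O(r)}$. If a fixed algorithm decided $\mathcal{L}$ at length $r$ in space $2^{r/(2A)}$, then a program of length $O(r)$ would print $t^{(r)}$ in space $O(\sqrt n)$. This is impossible for large $r$, so (TS) holds.
\end{proof}

\begin{example}
The real $n\times n\times n$ tensors of complex rank less than $n^2/3$ form a set with empty interior, defined by an existential formula in $O(n^3)$ variables. Under (TS), one can thus print in polynomial time a single rational tensor of rank at least $n^2/3$.
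\end{example}

\subsection{Schubert coefficients revisited}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
We show that (TS) places every enumerative function $c$ in $\SP$. The theorem then follows from Propositions~\ref{prop:enumerative} and~\ref{prop:universal}.

Put $B_{I,m}=B_k(I)$ with $k=s^{C_0}+Ne(m+2)+1$. By Lemma~\ref{lem:volume}, this set has smaller volume than a cube of side $2^{-e(m+2)}$, and these sets form a thin family. By Theorem~\ref{thm:main3}, for all but finitely many $I$ we can compute in polynomial time a string $t$, of length $m$ say, such that $y=\Gamma(t)\in[0,1]^N$ is $k$-regular. Both $k$ and the length of $y$ are polynomial in $|I|$. The rule of Proposition~\ref{prop:rule}, applied to $(I,k,y)$, counts exactly $c(I)$ objects. The finitely many remaining inputs are handled by a table.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:flat}}\label{app:flat}

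The argument makes quantitative a classical fact: a nonzero form of degree $d$ cannot have multiplicity greater than $\frac N{N+1}d$ at all vertices of a simplex.

The set $S$ of $(d,\eta)$-apexes is compact, and we may assume that it lies in no hyperplane. Choose $z^0,\dots,z^N\in S$ spanning a simplex of maximal volume, and let $\beta_0(z),\dots,\beta_N(z)$ be the barycentric coordinates. By maximality, $|\beta_i|\leq1$ on $S$. Renumber the vertices and rescale $P$ so that $\|P\|_{z^i}\leq\|P\|_{z^0}=1$ for all $i$.

Let $d'$ be the largest integer less than $(1+\delta)d$, so that $d\leq d'\leq2d$. Let $Q$ be the Taylor polynomial of $P$ of order $d'$ at $z^0$. Then $\|Q\|_{z^0}=1$. Expanded at $z^i$, the monomial $(z-z^0)^\gamma$ has $\ell^1$-norm at most $3^{|\gamma|}$. Since $z^0$ is an apex, the expansion of $P-Q$ at $z^i$ has $\ell^1$-norm at most $\sum_{r>d}(3N\eta)^r\leq(3N\eta)^d$. Since $z^i$ is an apex too, we obtain
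\begin{equation}\label{eq:low}
\sum_{|\gamma|\leq(1-\delta)d}|Q_\gamma(z^i)|\leq(3N\eta)^d+(N+1)^d\eta^d\leq(5N\eta)^d .
\end{equation}

Let $\tilde Q(b_0,\dots,b_N)$ be the form of degree $d'$ with $Q=\tilde Q(\beta_0,\dots,\beta_N)$. For every $i$ we have
\[
\tilde Q=\sum_\gamma Q_\gamma(z^i)\Big(\sum_{j\neq i}b_j(z^j-z^i)\Big)^{\gamma}\Big(\sum_jb_j\Big)^{d'-|\gamma|},
\]
and each linear form here has $\ell^1$-norm at most $2N$. Take any monomial of degree $d'$. For some $i$, its degree in the variables other than $b_i$ is at most $\frac N{N+1}d'\leq(1-\delta)d$. With this choice of $i$, only the terms in \eqref{eq:low} contribute to its coefficient. Hence the $\ell^1$-norm of $\tilde Q$ is at most
\[
(N+1)(5N\eta)^d(2N)^{2d}\leq(40N^4\eta)^d .
\]

Let $\kappa\geq1$ be the largest $\ell^1$-norm of the affine functions $\beta_i$, expanded at $z^0$. Then $1=\|Q\|_{z^0}\leq\kappa^{2d}(40N^4\eta)^d$, so $\kappa\geq(40N^4\eta)^{-1/2}\geq2$. As $\beta_i(z^0)\in\{0,1\}$, some $\beta_i$ has a linear coefficient of absolute value at least $(\kappa-1)/N\geq\kappa/(2N)$. Divide this $\beta_i$ by the largest absolute value of its linear coefficients. The result is a function $a\cdot z-b$ with $\|a\|_\infty=1$, and on $S$ it is bounded by
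\[
2N/\kappa\leq13N^3\eta^{1/2}\leq\eta^{1/4}.
\]
This completes the proof.

\end{document}
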